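\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The Waring problem for $SL_n(\Z)$ and other families of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $w$ be a non-trivial group word. We prove that for all large $n$, every
matrix in $SL_n(\Z)$ is a product of three values of $w$. The number three is
optimal, and it replaces the bound $87$ of Avni and Meiri. The same holds for
$EL_n(R)$ whenever $R$ has finite stable range $r$ and $EL_d(R)$ has finite
commutator width for some $d\geq\max\{3,r+1\}$. We also show that for large
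$n$, every matrix in $SL_n(\Z)$ is a product of two commutators.
\end{abstract}

\section{Introduction}

Let $w=w(x_1,\dots,x_s)$ be a word, that is, an element of a free group. For
a group $G$, write $w(G)=\{w(g_1,\dots,g_s): g_i\in G\}$ for the set of its
values. The \emph{Waring problem} for a family of groups asks for the least
$k$ with the following property: for every non-trivial word $w$, all
sufficiently large groups $G$ in the family satisfy $w(G)^k=G$.

For finite non-abelian simple groups, Shalev \cite{Sh1} proved that $k\leq3$,
and Larsen, Shalev and Tiep \cite{LST1} proved that $k=2$. For finite
quasisimple groups the answer is $3$ \cite{LST2}. Avni, Gelander, Kassabov and
Shalev \cite{AGKS} showed that three factors suffice in $SL_n(\Z_p)$ when $p$
is large in terms of $n$ and $w$. For the family $SL_n(\Z)$, Avni and Meiri
\cite{AM} proved that $k\leq87$. As far as we know, this is the best bound so
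far, and the value of $k$ has remained open. We show that it is $3$:

\begin{thm}\label{main_z}
Let $w_1,w_2,w_3$ be non-trivial words. There is $n_0$ such that for every
$n\geq n_0$, the group $G=SL_n(\Z)$ satisfies
$$G=w_1(G)\,w_2(G)\,w_3(G).$$
On the other hand, $w(G)^2\neq G$ for $w=x^8$ and every $n\equiv2\pmod 4$.
\end{thm}

The first assertion is a special case of a theorem about conjugacy classes,
which holds over a large class of rings. The notation is explained in
Section~\ref{back}.

\begin{thm}\label{main}
Let $R$ be an associative ring with $1$ of stable range at most $r$. Suppose
that for some $d\geq\max\{3,r+1\}$, every element of $EL_d(R)$ is a product of
$\nu$ commutators. Let $W$ be a non-empty finite set of non-trivial words.
Then there is $n_0=n_0(W,d,\nu)$ such that for every $n\geq n_0$, the group
$G=EL_n(R)$ has a conjugacy class $\C$ satisfying
$$\C=\C^{-1},\qquad \C^3=G,\qquad \C\subseteq w(G)\ \text{ for all }w\in W.$$
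\end{thm}

The ring $\Z$ has stable range $2$. By Carter and Keller \cite{CK}, every
element of $SL_3(\Z)$ is a product of boundedly many elementary matrices, and
each of these is a commutator. So Theorem~\ref{main} applies to $\Z$.

Dennis and Vaserstein \cite{DV} proved that six commutators suffice in
$SL_n(\Z)$ for large $n$. In Theorem~\ref{main}, the set $\C^2=\C\C^{-1}$
consists of commutators, and so does $\C$ if $W$ contains the commutator word.
This gives:

\begin{cor}\label{comm}
For all large $n$, every element of $SL_n(\Z)$ is a product of two
commutators. The same holds in $EL_n(R)$ for every ring $R$ as in
Theorem~\ref{main}.
\end{cor}

The theorem of Carter and Keller holds for the ring of integers of any number
field. Such a ring has stable range $2$, and $SL_n=EL_n$ over it for $n\geq3$
\cite{BMS}. A commutative local ring has stable range $1$, and Gaussian
elimination bounds $\nu$ for $d=3$ by an absolute constant. Hence:

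\begin{cor}\label{rings}
The first assertion of Theorem~\ref{main_z} holds with $\Z$ replaced by the
ring of integers of a number field. It also holds over every commutative local
ring, for example $\Z_p$, with $n_0$ depending only on the words.
\end{cor}

\begin{rem}
The assumption on commutators in Theorem~\ref{main} is necessary, by
Corollary~\ref{comm}. It does not follow from finiteness of the stable range:
it fails for $R=\mathbb{C}[x]$ \cite{vdK,DV}.
\end{rem}

Shalev has asked whether every element of $SL_n(\Z)$, $n\geq3$, is a single
commutator (see \cite{Sh2}). We do not settle that question. We do obtain a
positive answer for matrices without large eigenspaces:

\begin{thm}\label{two}
There is an absolute constant $\epsilon>0$ with the following property. Let
$w_1,w_2$ be non-trivial words, let $n$ be large in terms of them, and let
$A\in G=SL_n(\Z)$. Suppose that for every prime $p$, all eigenspaces of $A$
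over $\overline{\F}_p$ have dimension at most $\epsilon n$. Then $A$ is a
commutator in $G$, and $A\in w_1(G)\,w_2(G)$.
\end{thm}

Our starting point is the work of Hadad \cite{Ha} on uniform Kazhdan constants,
which builds on Kassabov \cite{Ka} and on \cite{DV}. Hadad views $EL_{4b}(R)$
as $EL_4(M_b(R))$. He shows that each of its elements is a product of one
element of $EL_d(R)$ and a number of block elementary matrices which does not
depend on $b$. We use this uniformity in a different way. Since the number of
factors is fixed, we can place them in separate diagonal blocks of a larger
matrix, and that matrix lies in one fixed conjugacy class. The length of the
product then affects how large $n$ must be, but not the number of word values.

Two other ingredients are familiar. Factoring a matrix into triangular matrices
with prescribed diagonals goes back to Sourour \cite{So}, and a similar
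spreading of a product along the diagonal is used over division rings in
\cite{Gv}. The adjustment of the last columns in Proposition~\ref{square} is
the pole placement method of control theory \cite{Wo}.

\section{Background}\label{back}

\subsection{Word values}

The set $w(G)$ contains $1$ and is closed under conjugation. A homomorphism
$G\to H$ maps $w(G)$ into $w(H)$, and $w(G\times H)=w(G)\times w(H)$. In
particular, a block diagonal matrix whose blocks are values of $w$ is again a
value of $w$. The next lemma is standard.

\begin{lem}\label{central}
Let $w$ be a non-trivial word and $p$ a prime. There is a finite $p$-group in
which some value of $w$ is central of order $p$.
\end{lem}

\begin{proof}
Free groups are residually finite $p$-groups. Let $P$ be a finite $p$-quotient
of smallest order in which $w$ is non-trivial, and let $Z\leq P$ be central of
order $p$. Then $w$ is trivial in $P/Z$, so its image in $P$ generates $Z$.
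\end{proof}

\subsection{Stable range}

\textbf{Notation:} Rings are associative and have a unit. Matrices act on the
left of columns, and $e_1,\dots,e_n$ is the standard basis of the right module
$R^n$. For $i\neq j$, the elementary matrix $e_{ij}(a)$ differs from the
identity only by the entry $a$ in position $(i,j)$. These matrices generate
$EL_n(R)$. This group contains all unitriangular matrices, and it contains the
image of $SL_n(\Z)=EL_n(\Z)$. We embed $GL_k(R)$ in the upper left corner of
$GL_n(R)$ for $k\leq n$.

\begin{defn}
A column $(a_1,\dots,a_k)^t$ is unimodular if $\sum Ra_i=R$. The ring $R$ has
stable range at most $r$ if, whenever $k\geq r$ and $(a_1,\dots,a_{k+1})^t$ is
unimodular, there are $t_i\in R$ for which $(a_i+t_ia_{k+1})_{i\leq k}$ is
unimodular.
\end{defn}

We use the following results of Bass and Vaserstein \cite{Va1,Va2}.

\begin{thm}\label{stab}
Let $R$ have stable range at most $r$.
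\begin{enumerate}
\item For $b\geq r$, the ring $M_b(R)$ has stable range at most $2$.
\item For $k\geq r+1$, the group $EL_k(R)$ is transitive on unimodular columns
of length $k$.
\item For $n\geq k\geq r+1$, we have $GL_k(R)\cap EL_n(R)=EL_k(R)$.
\end{enumerate}
\end{thm}

The rectangular form of the stable range condition is also due to Vaserstein
\cite{Va2}. We recall its proof.

\begin{lem}\label{rect}
Let $R$ have stable range at most $r$, and let $X$ be a left invertible
$(k+1)\times i$ matrix over $R$, where $k\geq i+r-1$. One can add left
multiples of the last row of $X$ to the other rows so that the top $k$ rows
form a left invertible matrix.
\end{lem}

\begin{proof}
For $i=1$ this is the definition. Let $i>1$. The conclusion is unaffected by
column operations and by row operations among the top $k$ rows. Add multiples
of the last row to make the top $k$ entries of the first column unimodular.
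Since $k\geq r+1$, we may assume that these entries are $(1,0,\dots,0)^t$. We
may then clear the rest of the first row. Deleting the first row and column
leaves a left invertible $k\times(i-1)$ matrix. Apply induction to it. The top
$k$ rows now have the form
$\left(\begin{smallmatrix}1&0\\ *&X'\end{smallmatrix}\right)$
with $X'$ left invertible, so they form a left invertible matrix.
\end{proof}

\subsection{$EL_n(R)$ and block elementary matrices}

A \emph{block elementary matrix} in $EL_{4b}(R)$ is an elementary $4\times4$
matrix over the ring $M_b(R)$. The identity counts as one.

\begin{thm}[{\cite[Lemmas 9 and 13]{DV}}]\label{dv}
Let $R$ have stable range at most $r$, and let $k\geq d\geq\max\{3,r\}$. Every
element of $GL_k(R)$ is a product of four unitriangular matrices and an element
of $GL_d(R)$. Every unitriangular matrix in $GL_k(R)$ is a product of two
commutators.
\end{thm}

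The next statement is Hadad's decomposition \cite[Section 3]{Ha}, with the
factor from $EL_d(R)$ written as a product of commutators. We include the
argument because our rings need not be finitely generated.

\begin{prop}\label{hadad}
Let $R$, $d$ and $\nu$ be as in Theorem~\ref{main}. There is $L=L(\nu)$ such
that for every $b\geq d$, every element of $EL_{4b}(R)$ is a product of $L$
block elementary matrices.
\end{prop}

\begin{proof}
Put $S=M_b(R)$. For $x,y\in GL_2(S)$, we have the following identities between
$2\times2$ matrices over $M_2(S)$:
\begin{align*}
\diag(xyx^{-1}y^{-1},1)&=\diag(x,x^{-1})\diag(y,y^{-1})\diag((yx)^{-1},yx),\\
\diag(x,x^{-1})&=e_{12}(x)\,e_{21}(-x^{-1})\,e_{12}(x-1)\,e_{21}(1)\,e_{12}(-1).
\end{align*}
An elementary $2\times2$ matrix over $M_2(S)$ is a product of four block
elementary matrices. So a commutator in $GL_2(S)=GL_{2b}(R)$, viewed in
$GL_{4b}(R)$, is a product of $60$ of them.

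Let $X\in EL_{4b}(R)$. The ring $S$ has stable range at most $2$. Hence a
bounded number of elementary row operations over $S$ turns a unimodular column
of length $3$ or $4$ into the last standard basis vector. Do this for the last
column of $X$, clear the last row, and repeat in the remaining $3\times3$
corner. This writes $X$ as a product of boundedly many block elementary
matrices and one matrix $Q\in GL_{2b}(R)$.

By Theorem~\ref{dv}, $Q$ is a product of eight commutators in $GL_{2b}(R)$ and
a matrix $Q'\in GL_d(R)$. All factors of $X$ other than $Q'$ lie in
$EL_{4b}(R)$. Therefore $Q'\in EL_d(R)$ by Theorem~\ref{stab}(3), and $Q'$ is a
product of $\nu$ commutators. The first paragraph now applies to these $8+\nu$
commutators.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We construct a class $\C$ which contains every block triangular matrix with
certain diagonal blocks. One factor from $\C$ will bring any matrix to a banded
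form, and two more will produce any banded matrix.

Call two polynomials \emph{comaximal} if they generate the unit ideal of
$\Z[t]$.

\begin{lem}\label{tri}
Let $X$ be a block upper or block lower triangular matrix over $R$, with
diagonal blocks $X_1,\dots,X_m$. Suppose that $f_i(X_i)=0$, where
$f_1,\dots,f_m\in\Z[t]$ are pairwise comaximal. Then $X$ is conjugate to
$\diag(X_1,\dots,X_m)$ by a unitriangular matrix.
\end{lem}

\begin{proof}
We treat the upper triangular case; the other is symmetric. Since $f_1$ is
comaximal with $f_2\cdots f_m$, induction reduces us to $m=2$. Choose
$\phi\in\Z[t]$ with $\phi\equiv0\pmod{f_1}$ and $\phi\equiv1\pmod{f_2}$.

Consider the commuting additive operators $\lambda(Z)=X_1Z$ and $\mu(Z)=ZX_2$
on rectangular matrices of the appropriate size. The operator
$\phi(\mu)-\phi(\lambda)=1$ is a multiple of $\mu-\lambda$ in
$\Z[\lambda,\mu]$. So $\mu-\lambda$ is invertible. The lemma follows from
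$$\begin{pmatrix}I&Z\\0&I\end{pmatrix}
\begin{pmatrix}X_1&0\\0&X_2\end{pmatrix}
\begin{pmatrix}I&-Z\\0&I\end{pmatrix}
=\begin{pmatrix}X_1&ZX_2-X_1Z\\0&X_2\end{pmatrix}.\qedhere$$
\end{proof}

For an odd prime $p$, put $f_p(t)=(t^p+1)/(t+1)$. Let $J_p\in SL_{p-1}(\Z)$ be
the matrix of multiplication by $t$ on $\Z[t]/(f_p)$. We write $J_p^{\oplus e}$
for the block diagonal sum of $e$ copies of $J_p$.

\begin{lem}\label{values}
\begin{enumerate}
\item The polynomials $t-1,f_3,f_5,f_7,\dots$ are pairwise comaximal.
\item For even $e$, the matrix $J_p^{\oplus e}$ is conjugate to its inverse in
$SL_{e(p-1)}(\Z)$.
\item For every non-trivial word $w$ there is an even number $e=e(w,p)$ such
that $J_p^{\oplus e}\in w(SL_{e(p-1)}(\Z))$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $f_p(1)=1$. Put $s=-t$ and $[a]=1+s+\dots+s^{a-1}$, so that
$f_p=[p]$. For $a>a'$ we have $[a]-s^{a-a'}[a']=[a-a']$. By Euclid's algorithm,
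the ideal $([p],[p'])$ contains $[1]=1$ when $p\neq p'$.

(2) The automorphism $t\mapsto t^{-1}$ of $\Z[t]/(f_p)$ conjugates $J_p$ to its
inverse. A sum of an even number of copies of it has determinant $1$.

(3) Apply Lemma~\ref{central} to the primes $2$ and $p$, and let $H$ be the
product of the two groups. Some $z\in w(H)$ is central of order $2p$. Let $z$
act on $\Z[t]/(f_p)$ as $t$, and induce this module from $\langle z\rangle$ to
$H$. Since $z$ is central, it acts on the induced lattice as a sum of
$[H:\langle z\rangle]$ copies of $J_p$. On two copies of this lattice, $H$ acts
with determinant $1$. Take $e=2[H:\langle z\rangle]$.
\end{proof}

\medskip\noindent\textbf{The class $\C$.}
Let $L$ be given by Proposition~\ref{hadad}, and let $p_1,\dots,p_{4L+4}$ be
the first $4L+4$ odd primes. Let $k_0$ be a common multiple of the numbers
$e(w,p_i)(p_i-1)$, for $w\in W$ and $1\leq i\leq4L+4$. Let $b$ be the largest
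multiple of $k_0$ with $4(L+1)b\leq n-5$, and write
$$c=4b,\qquad n=(L+1)c+\rho .$$
Then $5\leq\rho<4(L+1)k_0+5$. We choose $n_0$ so large that
$b\geq\max\{d,\rho\}$ for all $n\geq n_0$. (The bound $\rho\geq5$ is used only
in Section~\ref{last}.) Put
\begin{align*}
\Delta_i&=J_{p_i}^{\oplus b/(p_i-1)}\in SL_b(\Z) &&(1\leq i\leq4L+4),\\
\delta_j&=\diag(\Delta_{4j-3},\dots,\Delta_{4j})\in SL_c(\Z)
&&(1\leq j\leq L+1),\\
\Delta&=\diag(\delta_1,\dots,\delta_L,I_\rho,\delta_{L+1})\in SL_n(\Z).
\end{align*}
Let $\C$ be the conjugacy class of the image of $\Delta$ in $G=EL_n(R)$. By
Lemma~\ref{values}, $\C=\C^{-1}$ and $\C\subseteq w(G)$ for all $w\in W$.

By the \emph{small blocks} we mean the diagonal blocks $\Delta_i$ and $I_\rho$
of $\Delta$. Each has size at most $b$. Lemmas \ref{tri} and \ref{values}(1)
give:
\begin{quote}
$(*)$ The class $\C$ contains every matrix obtained from $\Delta$ by inserting
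arbitrary entries above the small blocks, and every matrix obtained by
inserting arbitrary entries below them.
\end{quote}

Call $T=(T_{ji})\in G$ \emph{banded} if $T_{ji}=1$ for $j=i+c$, and $T_{ji}=0$
for $j>i+c$.

\begin{prop}\label{first}
Every element of $G$ is conjugate in $G$ to a matrix $A$ such that $gA$ is
banded for some $g\in\C$.
\end{prop}

\begin{proof}
For an $n\times n$ matrix $X$, let $X[k,i]$ be its upper left $k\times i$
submatrix. We first show that every $X\in G$ is conjugate to a matrix $A$ for
which
\begin{equation}\label{corner}
A[i+r,i]\ \text{ is left invertible for }1\leq i\leq n-r.
\end{equation}

The condition holds for $X$ and $i=n-r$, since $X$ is invertible. Suppose that
it holds for all indices larger than $i$. Then $X[i+r+1,i]$ is left invertible.
By Lemma~\ref{rect}, we can make $X[i+r,i]$ left invertible by adding multiples
of row $i+r+1$ to the rows above it. These operations take place within the top
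$i+r+1$ rows, so they preserve the condition for larger indices.

By descending induction we find an upper unitriangular $u$ such that $uX$
satisfies \eqref{corner}. Multiplying on the right by $u^{-1}$ multiplies each
upper left submatrix on the right by an invertible matrix. So $A=uXu^{-1}$
satisfies \eqref{corner} as well.

We now define $g$ row by row. For $j\leq c$, its $j$-th row is that of
$\Delta$. For $j>c$, its $j$-th row is that of $\Delta$ plus
$(z_j,0,\dots,0)$, where $z_j$ is a row of length $j-b$. The new entries lie
below the small blocks, so $g\in\C$ by $(*)$.

The first $j-c$ entries of the $j$-th row of $gA$ are those of $\Delta A$, plus
$z_j\,A[j-b,j-c]$. Since $c-b\geq r$, the matrix $A[j-b,j-c]$ is left
invertible by \eqref{corner}. We can therefore choose $z_j$ so that these
entries are $(0,\dots,0,1)$. Then $gA$ is banded.
\end{proof}

\begin{lem}\label{shift}
Every banded $T\in G$ is conjugate in $G$ to a matrix
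$$\begin{pmatrix}0&h\\ I_{n-c}&y\end{pmatrix}
\qquad\text{with }h\in EL_c(R).$$
\end{lem}

\begin{proof}
Put $e_i'=e_i$ for $i\leq c$, and $e'_{i+c}=Te_i'$ for $i\leq n-c$. Since $T$
is banded, induction gives $e_i'\in e_i+\sum_{j<i}e_jR$. So the $e_i'$ form a
basis, and the change of basis is unitriangular. In this basis $T$ has the
stated shape, for some $c\times c$ matrix $h$. Now
$$\begin{pmatrix}0&h\\ I_{n-c}&y\end{pmatrix}
=\begin{pmatrix}h&0\\0&I_{n-c}\end{pmatrix}
\begin{pmatrix}I_c&0\\ y&I_{n-c}\end{pmatrix}
\begin{pmatrix}0&I_c\\ I_{n-c}&0\end{pmatrix}.$$
The last factor lies in $SL_n(\Z)$ because $c$ is even. Hence
$\diag(h,I_{n-c})\in G$, and $h\in EL_c(R)$ by Theorem~\ref{stab}(3).
\end{proof}

The next lemma is where Hadad's decomposition enters.

\begin{lem}\label{absorb}
Every $P\in EL_c(R)$ can be written as $P=\beta_L\cdots\beta_1$, where
$\beta_j$ is conjugate to $\delta_j$ in $EL_c(R)$.
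\end{lem}

\begin{proof}
By Proposition~\ref{hadad}, there are block elementary matrices $E_j$ with
$$P=E_L\cdots E_1\,\delta_L\cdots\delta_1.$$
Put $\gamma_j=\delta_L\cdots\delta_{j+1}$, with $\gamma_L=I$, and put
$\beta_j=(\gamma_j^{-1}E_j\gamma_j)\,\delta_j$. Then
$\beta_L\cdots\beta_1=P$.

The matrix $\gamma_j$ is diagonal over $M_b(R)$, so $\gamma_j^{-1}E_j\gamma_j$
is block elementary. Thus $\beta_j$ is block triangular, with diagonal blocks
$\Delta_{4j-3},\dots,\Delta_{4j}$. Lemma~\ref{tri} shows that it is conjugate
to $\delta_j$ in $EL_c(R)$.
\end{proof}

\begin{prop}\label{square}
Every banded $T\in G$ lies in $\C^2$.
\end{prop}

\begin{proof}
Insert the entry $1$ into $\Delta$ at each position $(i+c,i)$. The resulting
matrix is banded, and it lies in $\C$ by $(*)$. By Lemma~\ref{shift}, we obtain
a matrix $C\in\C$, and we may replace $T$ by a conjugate, so that
$$C=\begin{pmatrix}0&h_0\\ I_{n-c}&y_0\end{pmatrix},\qquad
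T=\begin{pmatrix}0&h\\ I_{n-c}&y\end{pmatrix},\qquad h_0,h\in EL_c(R).$$
We will find $B\in\C$ such that $TB$ is conjugate to $C$.

Put $\eta=\delta_{L+1}$ and $P=h_0\eta^{-1}h^{-1}$. Write
$P=\beta_L\cdots\beta_1$ as in Lemma~\ref{absorb}, and let
$$\beta=\diag(\beta_1,\dots,\beta_L,I_\rho),\qquad
B=\begin{pmatrix}\beta&x\\0&\eta\end{pmatrix}.$$
Here $x$ is an $(n-c)\times c$ matrix which we choose below. For every $x$ we
have $B\in\C$. Indeed, conjugation by a block diagonal element of $G$ replaces
each $\beta_j$ by $\delta_j$, and then $(*)$ applies.

Put $D_j=(\beta_L\cdots\beta_j)^{-1}$ for $1\leq j\leq L$, and $D_{L+1}=I_c$.
Then $D_1=P^{-1}$ and $\beta_jD_j=D_{j+1}$. The matrix
$$D=\diag(D_1,\dots,D_L,I_{\rho+c})\in G$$
can be split in two ways:
$$D=\diag(P^{-1},D')=\diag(D'',I_c).$$
The relations $\beta_jD_j=D_{j+1}$ say that $\beta D''=D'$. Therefore
$$D^{-1}TBD=
\begin{pmatrix}P&0\\0&D'^{-1}\end{pmatrix}
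\begin{pmatrix}0&h\eta\\ \beta&x+y\eta\end{pmatrix}
\begin{pmatrix}D''&0\\0&I_c\end{pmatrix}
=\begin{pmatrix}0&h_0\\ I_{n-c}&D'^{-1}(x+y\eta)\end{pmatrix}.$$
For $x=D'y_0-y\eta$, the right hand side equals $C$. Hence
$T=(DCD^{-1})B^{-1}\in\C\C^{-1}=\C^2$.
\end{proof}

We can now complete the proof of Theorem~\ref{main}. By
Proposition~\ref{first}, every element of $G$ is conjugate to $g^{-1}T$, with
$g\in\C$ and $T$ banded. By Proposition~\ref{square},
$g^{-1}T\in\C^{-1}\C^2=\C^3$. Since $\C^3$ is closed under conjugation,
$\C^3=G$. \qed

\section{Proofs of Theorems \ref{main_z} and \ref{two}}\label{last}

The first assertion of Theorem~\ref{main_z} is Theorem~\ref{main} for $R=\Z$
and $W=\{w_1,w_2,w_3\}$. The second follows from the next lemma by reducing
$-I\in SL_n(\Z)$ modulo $3$. The obstruction comes from a central element, as
it does for the quasisimple groups in \cite{LST2}.

\begin{lem}
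If $x^8y^8=-I$ in $GL_n(\F_3)$, then $4$ divides $n$.
\end{lem}

\begin{proof}
Let $x_2$ and $y_2$ be the $2$-parts of $x$ and $y$. Taking $2$-parts in
$x^8=-y^{-8}$ gives $x_2^8=-y_2^{-8}$. Call this element $z$. It has $2$-power
order, so
$$\F_3^n=\ker(z-1)\oplus\operatorname{im}(z-1).$$
Both summands are invariant under $x_2$ and $y_2$, since these commute
with~$z$.

On the first summand, every eigenvalue of $y_2$ has order $16$. On the second,
every eigenvalue of $x_2$ has order divisible by $16$. The order of $3$ modulo
$16$ is $4$, so all these eigenvalues have degree divisible by $4$ over $\F_3$.
Hence both summands have dimension divisible by $4$.
\end{proof}

For Theorem~\ref{two} we need Ekedahl's sieve \cite{Ek}, in the following
form. Let $Z$ be a closed subscheme of $\mathbb{A}^N_{\Z}$ whose generic fibre
has codimension at least $2$, and suppose that $Z(\F_p)\neq\F_p^N$ for every
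prime $p$. Then some point of $\Z^N$ lies outside $Z$ modulo every prime.

\begin{proof}[Proof of Theorem \ref{two}]
Use the notation of Section~\ref{proof} with $R=\Z$ and $W=\{w_1,w_2\}$. The
constant $L$ is now absolute. Put $\epsilon=1/(4L+5)$. Since $\rho\leq b$, we
have $\epsilon n\leq b$. So for every prime $p$ and every monic
$\phi\in\F_p[t]$ of degree $k$,
\begin{equation}\label{kernel}
\dim_{\F_p}\ker\phi(A)\leq kb .
\end{equation}
By Proposition~\ref{square}, it suffices to conjugate $A$ to a banded matrix.

We look for $v_1,\dots,v_c\in\Z^n$ such that, modulo every prime,
\begin{enumerate}
\item[(a)] the vectors $A^jv_i$ with $0\leq j\leq L$ are linearly independent;
\item[(b)] the vectors $A^jv_i$ with $0\leq j\leq L+1$ span the whole space.
\end{enumerate}
The failure of (a) or (b) defines a closed subscheme $Z$ of
$\mathbb{A}^{nc}_{\Z}$. Fix $p$ and choose the $v_i\in\F_p^n$ independently and
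uniformly at random.

If (a) fails, then $\sum\phi_i(A)v_i=0$ for some non-zero tuple
$(\phi_1,\dots,\phi_c)$ of polynomials of degree at most $L$. There are at most
$p^{k+(L+1-k)c}$ tuples whose greatest common divisor $\phi$ has degree $k$.
For each of them, the sum is uniformly distributed on the image of $\phi(A)$.
By \eqref{kernel}, it vanishes with probability at most $p^{kb-n}$. So (a)
fails with probability at most
$$\sum_{k\geq0}p^{-\rho-k(c-b-1)}\leq2p^{-5}.$$

If (b) fails, then some non-zero row vector $\xi$ satisfies $\xi A^jv_i=0$ for
all $i$ and all $j\leq L+1$. For a given $\xi$ this has probability $p^{-kc}$,
where $k$ is the dimension of the span of $\xi,\xi A,\dots,\xi A^{L+1}$. If
$k\leq L+1$, then $\xi\phi(A)=0$ for a monic $\phi$ of degree $k$. By
\eqref{kernel}, there are at most $p^{k+kb}$ such $\xi$. There are at most
$p^n$ vectors $\xi$ with $k=L+2$. So (b) fails with probability at most
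$$p^{\rho-c}+\sum_{k\geq1}p^{-k(c-b-1)}\leq3p^{-5}.$$

Thus $|Z(\F_p)|\leq5p^{nc-5}\leq p^{nc-2}$ for every $p$. A hypersurface over
$\mathbb{Q}$ has $\gg p^{nc-1}$ points modulo $p$ for infinitely many $p$, by
the theorems of Lang--Weil and Chebotarev. Hence the generic fibre of $Z$ has
codimension at least $2$, and Ekedahl's sieve provides the vectors $v_i$.

By (a), the vectors $A^jv_i$ with $j\leq L$ form a basis of a direct summand
$V$ of $\Z^n$ of corank $\rho$. By (b), $A^{L+1}$ maps $\sum\Z v_i$ onto
$\Z^n/V$. After changing the basis of $\sum\Z v_i$, we may assume that
$A^{L+1}v_1,\dots,A^{L+1}v_\rho$ give a basis of $\Z^n/V$. Then the vectors
$$e'_{jc+i}=A^jv_i\qquad(1\leq i\leq c,\ \ j\geq0,\ \ jc+i\leq n)$$
form a basis of $\Z^n$, and $Ae_i'=e'_{i+c}$ for $i\leq n-c$.

This basis contains $L+2$ iterates of $v_1$ and $L+1$ iterates of $v_c$. By
changing the sign of $v_1$ or $v_c$ if necessary, we make its determinant equal
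to $1$. So $A$ is conjugate in $SL_n(\Z)$ to a banded matrix, and
$A\in\C^2=\C\C^{-1}$. Hence $A$ is a commutator and lies in $w_1(G)\,w_2(G)$.
\end{proof}

\end{document}
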